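\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem*{mainthm}{Main Theorem}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\CP{\mathbb{CP}}
\newcommand\fs{\mathfrak{s}}
\newcommand\ee{\mathrm{e}}
\newcommand\eps{\varepsilon}
\newcommand\pa{\partial}
\DeclareMathOperator\sgn{sgn}

\title{Flat Conformal Structures on Circle Bundles\\ of Arbitrary Euler Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every oriented circle bundle over a closed oriented surface carries a flat conformal structure, once the genus exceeds an absolute constant. This disproves the conformal form of the Gromov--Lawson--Thurston conjecture. The structures come from spherical edge spaces with large cone angles, which we truncate along the edge and then reflect. We also compute their eta invariants.

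\medskip
\noindent\emph{Key words:} flat conformal structures; circle bundles; edge spaces; branched covers; eta invariant

\noindent\emph{Mathematics Subject Classification:} 57M50; 53C18; 57M12; 58J28
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

A flat conformal structure on a three-manifold is an atlas with values in $S^3$ whose transition maps are M\"obius transformations. Equivalently, it is a conformal class of locally conformally flat metrics. Circle bundles have long been the test case for the existence problem. Write $Y_{g,e}$ for the oriented circle bundle with Euler number $e$ over the closed oriented surface $\Sigma_g$ of genus $g$. It has a flat conformal structure if $g=0$ or $e=0$, and Goldman~\cite{Go83} proved that it has none if $g=1$ and $e\neq0$. The first examples with $g\ge2$ and $e\ne0$ are due to Gromov, Lawson and Thurston~\cite{GLT}, Kuiper~\cite{Ku} and Kapovich~\cite{Ka93}. Luo~\cite{Luo} raised the ratio $|e|/(2g-2)$ to $1/2$, and Anan'in and Chiovetto~\cite{AC} raised it to $3/5$, the largest value we know of in the literature.

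Gromov, Lawson and Thurston conjectured that the Milnor--Wood inequality
\begin{equation}\label{eq:GLT}
 |e|\le 2g-2
\end{equation}
is necessary. The conjecture is stated in two forms. The hyperbolic form asserts \eqref{eq:GLT} whenever the associated plane bundle has a complete hyperbolic metric; see \cite{AC,Br}. The conformal form asserts \eqref{eq:GLT} whenever $Y_{g,e}$ has a flat conformal structure; see \cite[Section~1]{Ho}. In this paper we disprove the conformal form, and we show that no other bound on $e$ in terms of $g$ can replace it.

Our approach loosely resembles the treatment of incomplete edge spaces by Albin and Gell-Redman~\cite{AG}. They remove a tubular neighborhood of the edge and compare boundary value problems on the manifold that remains. For an edge in a four-manifold whose link is a circle, they find that only the cone angle and the twisting of the normal bundle contribute. Our truncations occur in a nonlinear problem. Two spherical edge spaces that agree near their edges have truncations with the same boundary values. These can be glued by reflections, and the edge then cancels from the Euler number. The cone angle becomes a free parameter, with no effect on the genus.

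The edge spaces we use come from \emph{branched maps} $f\colon W\to S^3$. Here $W$ is an oriented three-manifold, and near each point $f$ has the form
\begin{equation}\label{eq:model}
 (z,t)\longmapsto (z^k,t),\qquad (z,t)\in\C\times\R,
\end{equation}
in oriented charts. We call $k\ge1$ the \emph{index} of the point. The points of index at least two form a one-dimensional submanifold $R(f)\subset W$, the \emph{edge} of $f$. The pull-back of the round metric has cone angle $2\pi k$ along it. We need control of the edge in $W$, whereas its image in $S^3$ may be arbitrary. In Section~\ref{sec:edge} we prove a relative version of the following.

\begin{Theorem}\label{thm:edge}
Let $L$ be a non-empty link in a closed, connected, oriented three-manifold $W$. There is a branched map $W\to S^3$ with edge $L$ and index two along $L$ if and only if $[L]=0$ in $H_1(W;\Z/2)$.
\end{Theorem}

This flexibility leads to our main result.

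\begin{mainthm}
There is an integer $g_0$ such that $Y_{g,e}$ admits a flat conformal structure for every $g\ge g_0$ and every $e\in\Z$. For fixed $g$, the holonomies of these structures are all pulled back from one representation of $\pi_1\Sigma_g$, whose image is discrete.
\end{mainthm}

These structures are not quotients of domains in $S^3$, so the theorem does not decide the hyperbolic form of the conjecture. It does show that \eqref{eq:GLT} cannot be detected on the end of the plane bundle alone.

\begin{Corollary}\label{cor:ends}
For $g\ge g_0$, every oriented plane bundle over $\Sigma_g$ has a complete, conformally compact metric with constant curvature $-1$ outside a compact set.
\end{Corollary}

Although the structures are smooth, an edge term survives in their spectrum. Let $\eta$ be the eta invariant of the odd signature operator. It is a conformal invariant~\cite{APS}, and we normalize it so that $\sgn(Z)=\frac13\int_Zp_1-\eta(\pa Z)$ for a four-manifold $Z$ with product collar.

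\begin{Theorem}\label{thm:eta}
Let $e>0$, and orient $Y_{g,e}$ as the boundary of the disc bundle whose zero section has self-intersection $e$. The structure constructed in the Main Theorem has $\eta=-1-e$.
\end{Theorem}

The conformal boundary of a hyperbolic metric on this disc bundle would have $\eta=-1$. The difference equals the term $\frac13(1-\beta^2)e$ of the signature formula for cone angle $2\pi\beta$ \cite{AL,AG}, with $\beta=2$.

The proof of the Main Theorem runs as follows. In Section~\ref{sec:periodic} we construct periodic immersions $F\times\R\to S^3$, where $F$ is a surface with boundary and the period acts by Dehn twists. In Section~\ref{sec:fillings} we place two such surfaces in a trivial circle bundle $X$ with boundary, and we realize $X$ as the truncation of an edge space. Cutting $X$ along either surface and inserting periods of the immersion enlarges the cone angle, but it does not move the image of the edge. Along one surface this operation changes the relative Euler number of $X$, and along the other it does not. We obtain immersed circle bundles with identical boundary values whose relative Euler numbers differ by any prescribed integer. In Section~\ref{sec:main} we truncate along chains of round balls and reflect. The genus depends only on the number of balls, hence not on $e$.

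Several ingredients are classical. Lemma~\ref{lem:alexander} is Alexander's construction of branched covers~\cite{Al}. Lemma~\ref{lem:moves} combines the move of Montesinos (see~\cite{Mon}) with the three-dimensional analogue of bubbling~\cite{GKM}. Theorem~\ref{thm:edge} resembles Saeki's theorem on singular loci of maps to surfaces~\cite{Sa}. The insertion of periods is an analogue of grafting of projective structures~\cite{Go87}, and the first example of different immersed fillings of one boundary is Milnor's plane curve (see~\cite{Po}). Chains of balls are the basic tool of \cite{GLT,Ku,Ka93}. Upper bounds on $e$ for hyperbolic plane bundles are discussed in \cite{Ho,Ka08}. We have not estimated $g_0$, and we do not know whether one can take $g_0=2$.

\section{Branched maps and spin structures}\label{sec:prelim}

This section contains a normal form near the edge and the facts about spin structures that we use. Three-manifolds are oriented, and immersions between them preserve orientation. We pass freely between piecewise linear and smooth descriptions, as is permitted in dimension three~\cite{Moi}.

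\subsection{A normal form near the edge}

\begin{Lemma}\label{lem:normal}
Let $f\colon W\to S^3$ be a branched map with $W$ closed, and let $U$ be a component of $R(f)$ of index $k$. Let $D^2\times S^1\subset W$ be an oriented tubular neighborhood of $U$ that misses the rest of the edge. One can change $f$ near $D^2\times S^1$, keeping its edge, so that
\[
 f(z,t)=j(z^k,t)\qquad\text{on } D^2\times S^1
\]
for an embedding $j\colon D^2\times S^1\to S^3$. The knot $f(U)$ can be made disjoint from any given knot.
\end{Lemma}

\begin{proof}
In a chart \eqref{eq:model}, the map $f$ is proper over a small ball, so it can be composed there with a compactly supported isotopy of that ball. Finitely many such changes put $f|_U$ in general position. It is then an embedding and misses the given knot.

Let $N$ be a thin tubular neighborhood of $f(U)$. The component of $f^{-1}(N)$ containing $U$ is a tubular neighborhood of $U$ and a $k$-fold cyclic branched cover of $N$. The given longitude of $U$ maps to the class of a longitude of $N$, which we use to trivialize $N$. The lifted trivialization gives the stated formula. By uniqueness of framed tubular neighborhoods, precomposing $f$ with an isotopy makes it the given trivialization.
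\end{proof}

\subsection{Spin structures}

Let $\fs$ be a spin structure on a three-manifold and let $\gamma$ be a framed knot. The tangent vector and the framing determine a loop of oriented frames. Put $q_\fs(\gamma)=1\in\Z/2$ if this loop lifts to a closed loop in the spin bundle, and $q_\fs(\gamma)=0$ otherwise. Curves on a surface are always framed by the surface. We use the following standard facts.
\begin{enumerate}\itemsep=0pt
\item[(a)] Changing $\fs$ by $\omega\in H^1(\,\cdot\,;\Z/2)$ adds $\omega(\gamma)$ to $q_\fs(\gamma)$.
\item[(b)] The boundary of an embedded disc has $q_\fs=0$. A spin structure on the complement of a knot extends over the knot if and only if $q_\fs=0$ on the meridian.
\item[(c)] On an embedded oriented surface, $q_\fs$ depends only on the mod $2$ homology class, and $q_\fs(x+y)=q_\fs(x)+q_\fs(y)+x\cdot y$; see~\cite{Jo}.
\end{enumerate}

A branched map $f$ pulls back the spin structure of $S^3$ to a spin structure $\fs_f$ on $W\setminus R(f)$. A loop of frames traversed twice always lifts to a closed loop. Hence:
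\begin{enumerate}
\item[(d)] If $f$ maps $\gamma$, with its framing, twice around a framed closed curve, then $q_{\fs_f}(\gamma)=1$. In particular, $\fs_f$ does not extend over an edge of index two.
\end{enumerate}

\section{Branched maps with prescribed edge}\label{sec:edge}

The goal of this section is to show that (d) is the only obstruction to prescribing the edge.

\begin{Theorem}\label{thm:relative}
Let $W$ be closed, and let $H\subset W$ be a compact submanifold of codimension zero, possibly empty, with $W\setminus H$ connected. Let $f_0$ be a branched map on a neighborhood of $H$ whose edge $R_0$ is a link in the interior of $H$, possibly empty. Let $L\subset W\setminus H$ be a non-empty link. Suppose that $W\setminus(R_0\cup L)$ has a spin structure $\fs$ that is isomorphic to $\fs_{f_0}$ over $H\setminus R_0$ and extends over no component of $L$. Then $f_0|_H$ extends to a branched map $f\colon W\to S^3$ with $R(f)=R_0\cup L$ and index two along $L$.
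\end{Theorem}

We first extend $f_0$ with an uncontrolled edge, and then modify the edge by local moves.

\subsection{Extension with an uncontrolled edge}

\begin{Lemma}\label{lem:alexander}
The map $f_0|_H$ extends to a branched map on $W$ with edge $R_0\cup B$, where $B\subset W\setminus H$ is a link of index two.
\end{Lemma}

\begin{proof}
Enlarge $H$ by a collar to $H'$, and choose the point $\infty\in S^3$ outside $f_0(\pa H')$. Triangulate $W$ so that $H'$ is a full subcomplex and $f_0$ embeds each simplex of $\pa H'$ linearly in $\R^3$. Send the vertices outside $H'$ to generic points of $\R^3$. Each tetrahedron outside $H'$ then has a non-degenerate linear map to $\R^3$. If this map preserves orientation, use it. Otherwise use the same map on the boundary, and send the tetrahedron homeomorphically onto the closure of the complement of its linear image in $S^3$. The resulting extension preserves orientation on every tetrahedron, so it is a local homeomorphism across every open triangle.

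Along an open one-simplex not in the interior of $H'$, the extension has the form \eqref{eq:model}. Near a vertex of such a simplex it is the cone on a branched cover $S^2\to S^2$. Choose small balls about these vertices and thinner tubes about these one-simplices, all disjoint from $H$. In each tube, perturb $z^k$ near $z=0$ to a map with $k-1$ simple critical points. For a generic perturbation, the boundary of each ball now carries a simple branched cover $S^2\to S^2$, of some degree $d$.

By the theorem of L\"uroth and Clebsch, any two simple branched covers $S^2\to S^2$ of the same degree are equivalent under orientation-preserving homeomorphisms of source and target; see~\cite{BE}. One such cover is the boundary of the cover $D^3\to D^3$ branched over $d-1$ trivial arcs with monodromies $(1\,2),(2\,3),\dots,(d-1\;d)$. Homeomorphisms of $S^2$ extend over $D^3$, so we can replace each cone by a copy of this cover. The new part of the edge is then a link of index two.
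\end{proof}

\subsection{Births and band moves}

A \emph{birth} adds to a link the boundary of a small disc disjoint from it. A \emph{band} is an embedded rectangle that meets the link exactly in two opposite sides, and the \emph{band move} replaces these sides by the other two. Links are unoriented here.

\begin{Lemma}\label{lem:moves}
Let $f\colon W\to S^3$ be a branched map. Any birth on $R(f)$, and any band move on components of index two, can be realized by changing $f$ in a neighborhood of the disc or band. The new components have index two.
\end{Lemma}

\begin{proof}
Isotopies of the edge are realized by precomposing $f$ with isotopies of $W$, so we may argue up to isotopy.

Let $D\subset W\setminus R(f)$ be a disc on which $f$ is injective. Slit $W$ along $D$, slit a copy of $S^3$ along $f(D)$, and glue the two crosswise. The slit copy of $S^3$ is a ball, so the result is again $W$, by an identification that is the identity away from $D$. The map given by $f$ on the first piece and by the identity on the second is branched. Its edge is $R(f)\cup\pa D$, with index two along $\pa D$. This realizes births.

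Now consider a band. After an isotopy, near each end there is a chart in which $f(z,t)=(z^2,t)$ and the band is $\{z\in[0,\infty),\ |t|\le\delta\}$. By general position $f$ is injective on the core of the band. Since it is locally injective on the band, it is injective on the whole band once this is narrow enough. Shorten the band at each end to $\{z\ge\nu\}$, with $\nu>0$ very small, and perform the previous construction along the resulting disc $D$.

Fix one end, and choose a small $\rho$ with $\nu^2<\rho$. Over $\{|w|\le\rho\}\times[-\delta/2,\delta/2]$, the two sheets of $w=z^2$ and the new sheet together form a product
\[
 p\times\mathrm{id}\colon\ \Delta\times[-\delta/2,\delta/2]\longrightarrow\{|w|\le\rho\}\times[-\delta/2,\delta/2].
\]
Here $p$ is a connected three-fold cover with two simple critical points, $z=0$ and $z=\nu$. Thus $\Delta$ is a disc. The monodromy consists of two different transpositions, so $p$ is equivalent to $\zeta\mapsto\zeta^3-3\zeta$ over a large disc.

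Consider the loop of polynomials
\[
 p_s(\zeta)=\zeta^3-3\ee^{\pm2\pi is}\zeta,\qquad 0\le s\le1 .
\]
Using a cutoff on a large annulus, make $p_s$ independent of $s$ near $\pa\Delta$. This creates no new critical points, because the cubic term dominates there. Replace $p\times\mathrm{id}$ by $(\zeta,t)\mapsto(p_{s(t)}(\zeta),t)$, where $s(t)$ increases from $0$ to $1$ and is constant near both ends. The critical points of $p_s$ are the square roots of $\ee^{\pm2\pi is}$. Hence we have inserted a half twist, of either sign, between two parallel strands of the edge.

In a disc with two marked points, all arcs joining them are isotopic. So the half twist takes place along the segment $[0,\nu]$ that was removed from the band. It replaces the two strands by a crossing, which is the same as joining $\pa D$ to $R(f)$ by a short band with a half twist. Do this at both ends, choosing the signs so that the two half twists cancel. The result is the given band move.
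\end{proof}

\subsection{Proof of Theorems \ref{thm:relative} and \ref{thm:edge}}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
Let $f$ and $B$ be given by Lemma~\ref{lem:alexander}. After an isotopy $B$ is disjoint from $L$. The difference of $\fs$ and $\fs_f$ is a class
\[
 \omega\in H^1\big(W\setminus(R_0\cup B\cup L);\Z/2\big).
\]
It vanishes on $H\setminus R_0$. By (b) and (d), it is non-zero on every meridian of $B\cup L$, so on each peripheral torus of $B\cup L$ it is dual to a single longitude. Represent $\omega$ by a map to a real projective space that is constant on $H\setminus R_0$ and realizes these longitudes, and take the transverse preimage of a hyperplane. This gives a compact embedded surface $S\subset W\setminus H$, not necessarily orientable, with $\pa S=B\cup L$. Since $W\setminus H$ is connected, we can add tubes to make $S$ connected.

As $L\neq\varnothing$, the surface $S$ is obtained from a collar of $B$ by attaching handles of index zero and one only. Therefore $L$ is obtained from $B$ by births, band moves and isotopies inside $W\setminus H$. Lemma~\ref{lem:moves} realizes each step.
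\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
The manifold $W$ is spin. So $W\setminus L$ has a spin structure extending over no component of $L$ exactly when some class in $H^1(W\setminus L;\Z/2)$ is non-zero on all meridians. This happens exactly when $[L]=0$. Necessity now follows from (d), and sufficiency from Theorem~\ref{thm:relative} with $H=\varnothing$.
\end{proof}

\section{Periodic immersions}\label{sec:periodic}

We now construct the pieces that will be inserted into a circle bundle. Their boundaries all lie on one torus in $S^3$, and it is essential that their boundary circles cancel in the homology of this torus. We arrange this by starting from a non-orientable surface.

We write $\tau_c$ for the Dehn twist along a curve $c$ on an oriented surface. All twists have the same handedness, chosen so that the regluing \eqref{eq:reglue} below by $\tau_c$ is $(-1)$-surgery on $c$. Given an immersion $\Phi\colon F\times\R\to S^3$, we write $q$ for the function $q_{\fs_\Phi}$ on curves in $F=F\times\{0\}$.

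\begin{Proposition}\label{prop:periodic}
There are an embedding $j_1\colon D^2\times S^1\to S^3$ and, for $i=0,1$, a compact connected oriented surface $F_i$, a homeomorphism $\psi_i$ of $F_i$ and an immersion $\Phi_i\colon F_i\times\R\to S^3$ with the following properties.
\begin{enumerate}\itemsep=0pt
\item[$1)$] $\Phi_i(\psi_i(p),s+1)=\Phi_i(p,s)$.
\item[$2)$] $F_0$ has genus three and two boundary circles. $F_1$ has genus five and four boundary circles.
\item[$3)$] Each boundary circle has a coordinate $t\in S^1$ in which
\[
 \Phi_i(t,s)=j_1\big(\ee^{\pm4\pi is},t\big),
\]
and nearby interior points are mapped outside $j_1(D^2\times S^1)$. On half of the circles of $\pa F_i$ the coordinate $t$ gives the boundary orientation, and on the other half it gives the opposite one.
\item[$4)$] $\psi_0=\tau_{c_1}^2\tau_{c_2}^2$ and $\psi_1=\tau_{c_0}\tau_{c_3}^2\tau_{c_4}^2$. On each surface the twisting curves are disjoint and have connected complement, and
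\[
 q(c_0)=1,\qquad q(c_1)=q(c_2)=q(c_3)=q(c_4)=0 .
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $T$ be the connected sum of a torus and a Klein bottle, with a disc removed. Let $c$ be a non-separating simple closed curve in the torus summand. Let $F_0\to T$ be the orientation cover, with deck involution $\iota$. As $\chi(T)=-3$, the surface $F_0$ has genus three and two boundary circles, which $\iota$ exchanges. The curve $c$ lifts to two curves $c_1,c_2$. Their complement is connected because $T\setminus c$ is connected and non-orientable. Since $\iota$ reverses orientation, we may take $\tau_{c_2}=\iota\tau_{c_1}^{-1}\iota$. Then $\psi_0=\tau_{c_1}^2\tau_{c_2}^2$ satisfies
\begin{equation}\label{eq:dihedral}
 \iota\psi_0\iota=\psi_0^{-1},\qquad \psi_0\iota=\tau_{c_1}^2\,\iota\,\tau_{c_1}^{-2}.
\end{equation}

Consider the orientation-preserving maps
\[
 \alpha(p,s)=(\iota(p),-s),\qquad \sigma(p,s)=(\psi_0(p),s+1)
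\]
of $F_0\times\R$. By \eqref{eq:dihedral} they generate an infinite dihedral group, and it acts freely because neither $\iota$ nor $\psi_0\iota$ has a fixed point. The quotient $M$ is a compact oriented three-manifold. It contains $T$ as the image of $F_0\times\{0\}$. Its boundary is a single torus, with coordinates $s\in\R/\Z$ and $t$, where $t$ parametrizes one circle of $\pa F_0$. Attach $D^2\times S^1$ by $z=\ee^{2\pi is}$, choosing the direction of $t$ so that the orientations agree. Call the closed manifold $\widehat M$ and the core of the solid torus $L$.

We claim that $M$ has a spin structure $\fs$ that does not extend over $L$ and has $q_\fs(c)=0$. The surface $T$ meets the meridian of $L$ once. So we obtain the first property by changing a spin structure of $\widehat M$ by the class dual to $T$.

For the second property, choose a simple closed curve $d\subset F_0$ that crosses $c_1$ once and misses $c_2$. The map $\psi_0$ acts trivially on $H_1(F_0;\Z/2)$. Hence $d\times[0,1]$ can be closed up, by a chain in one fiber, to a mod $2$ cycle in the interior of the mapping torus $(F_0\times\R)/\sigma$. This cycle has intersection number one with $c_1\cup c_2$, which is the full preimage of $c$. Its image in $M$ is therefore dual to a class that is non-zero on $c$ and zero on $\pa M$. Changing $\fs$ by this class if necessary proves the claim.

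Apply Theorem~\ref{thm:relative} to $\widehat M$ and $L$. For $H$ take a tubular neighborhood of $c$, and for $f_0$ an embedding that carries $c$ to a zero-framed unknot. Then apply Lemma~\ref{lem:normal} to $L$. We get a branched map $\widehat M\to S^3$ that is an immersion on $M$ and equals $j_1(z^2,t)$ on $D^2\times S^1$. Let $\Phi_0$ be its composition with $F_0\times\R\to M$. Property 1) is invariance under $\sigma$. Transport $t$ to the second boundary circle by $\iota$. Then 3) follows from invariance under $\alpha$, since $\iota$ reverses orientation. Finally $q(c_1)=q(c_2)=0$ by the choice of $f_0$.

Let $F_1\to F_0$ be the double cover defined by mod $2$ intersection with $d$, and let $\Phi_1$ be the pull-back of $\Phi_0$. The cover is trivial over the boundary, which gives 2) and 3). The curve $c_2$ lifts to two curves $c_3,c_4$, while the preimage $c_0$ of $c_1$ is connected. The complement of these three curves is connected, since the cover remains non-trivial over $F_0\setminus(c_1\cup c_2)$. The twist $\tau_{c_0}$ covers $\tau_{c_1}^2$, so $\psi_1$ covers $\psi_0$ and 1) holds. We have $q(c_3)=q(c_4)=q(c_2)=0$, and $q(c_0)=1$ by (d).
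\end{proof}

\section{Truncations with equal boundary values}\label{sec:fillings}

Let $P$ be the oriented surface of genus four with two boundary circles $\pa_1P$ and $\pa_2P$. An oriented circle bundle over $P$ that is trivialized over $\pa P$ has a \emph{relative Euler number}, the obstruction to extending the constant section. On its boundary tori we write $\theta$ for the fiber coordinate and $t$ for the base coordinate. The aim of this section is the following.

\begin{Theorem}\label{thm:fillings}
There are embeddings $j_1,j_2\colon D^2\times S^1\to S^3$ with disjoint images, and an integer $k>0$, with the following property. For all integers $a,b\ge0$ there are a circle bundle $X_{a,b}\to P$, trivialized over $\pa P$ and with relative Euler number $\pm a$, and an immersion $f_{a,b}\colon X_{a,b}\to S^3$ with boundary values
\begin{equation}\label{eq:bv}
 j_1\big(\ee^{i(k+8a+4b)\theta},t\big)\ \text{ over }\pa_1P,\qquad j_2\big(\ee^{2i\theta},t\big)\ \text{ over }\pa_2P .
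\end{equation}
Interior points near each boundary torus are mapped outside the corresponding solid torus.
\end{Theorem}

Put $X=P\times S^1$. Attach solid tori $V_1,V_2\cong D^2\times S^1$ to $X$ by $z=\ee^{i\theta}$, so that their meridians are fibers, choosing the direction of $t$ so that the orientations agree. Call the closed manifold $W$ and the two cores $U_1,U_2$. Choose disjoint simple closed curves $\gamma_1,\dots,\gamma_4\subset P$ with connected complement. We call the tori $\gamma_l\times S^1$ \emph{vertical}. We also fix four \emph{small} tori: these are unknotted tori in disjoint balls of $X$ that miss the vertical tori.

\begin{Claim}\label{claim:base}
For small $\eps>0$ there are disjoint embeddings of $F_0\times[-\eps,\eps]$ and $F_1\times[-\eps,\eps]$ in $X$, and a branched map $f\colon W\to S^3$ with edge $U_1\cup U_2$, such that:
\begin{enumerate}\itemsep=0pt
\item[$1)$] $f=\Phi_i$ on $F_i\times[-\eps,\eps]$, and the boundary circles of the surfaces $F_i\times\{s\}$ are circles $\{\theta=\mathrm{const}\}$ in $\pa V_1$, parametrized by $t$;
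\item[$2)$] $f(r\ee^{i\theta},t)=j_1(r\ee^{iu(\theta)},t)$ on $V_1$, where $u$ is an orientation-preserving covering of the circle;
\item[$3)$] $f(z,t)=j_2(z^2,t)$ on $V_2$ for an embedding $j_2$, and $f(U_1)\cap f(U_2)=\varnothing$;
\item[$4)$] $c_0$ is a fiber, and near it $F_1$ coincides with a vertical torus. The curves $c_1,\dots,c_4$ are meridians of the four small tori, and near them the surfaces coincide with these tori.
\end{enumerate}
\end{Claim}

\subsection{Enlarging the cone angle}

\begin{proof}[Proof of Theorem \ref{thm:fillings} assuming Claim \ref{claim:base}]
Cut $X$ along $F_1\times\{0\}$, and replace the two halves of the collar by $F_1\times[-\eps,a+\eps]$. The lower half $F_1\times[-\eps,0]$ is included by the identity, and the upper half by
\begin{equation}\label{eq:reglue}
 F_1\times[0,\eps]\longrightarrow F_1\times[a,a+\eps],\qquad (p,s)\longmapsto\big(\psi_1^a(p),s+a\big).
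\end{equation}
In the same way insert $F_0\times[0,b]$ along $F_0$. Call the result $X_{a,b}$. By the periodicity in Proposition~\ref{prop:periodic}, the maps $f$, $\Phi_0$ and $\Phi_1$ fit together to an immersion $f_{a,b}\colon X_{a,b}\to S^3$.

The second boundary torus is unchanged. In the first we have inserted annuli along circles $\{\theta=\mathrm{const}\}$, with no twisting, because $\psi_i$ is the identity near $\pa F_i$. Each period contributes two turns around the meridian of $j_1(D^2\times S^1)$ for each boundary circle. If $k$ is the degree of $u$, the new degree is therefore $k+2(4a+2b)$. Reparametrizing $\theta$ gives \eqref{eq:bv}.

As a manifold with parametrized boundary, $X_{a,b}$ is obtained from $X$ by cutting along $F_1$ and $F_0$ and regluing by $\psi_1^a$ and $\psi_0^b$. These maps are supported in annuli about the curves $c_m$. By part 4) of the claim, we may equally well cut along the small tori and one vertical torus, and reglue by the same twists. A twist along a meridian extends over the solid torus, so the small tori have no effect. On the vertical torus $\gamma_l\times S^1$, the map $\tau_{c_0}^a$ rotates the fibers by a function $\gamma_l\to S^1$ of degree $\pm a$. Thus $X_{a,b}$ is a circle bundle over $P$ with relative Euler number $\pm a$.

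It remains to separate the images of $j_1$ and $j_2$. Their cores are disjoint, so they become disjoint after restriction to a smaller concentric disc, which does not depend on $a$ or $b$. Extend $f_{a,b}$ radially over an exterior collar to reach the smaller tori.
\end{proof}

\subsection{The initial edge space}

\begin{proof}[Proof of Claim \ref{claim:base}]
We embed the surfaces so that the spin structures match, and then apply Theorem~\ref{thm:relative}.

\emph{Handles.} The twisting curves have connected complement. So we can choose three disjoint one-holed tori in $F_0$ and five in $F_1$, such that each twisting curve is a non-separating curve in a different one. We call these subsurfaces handles. The complement of the handles in $F_i$ is connected and planar.

In the handle containing $c_m$, for $1\le m\le4$, choose a curve $d_m$ that crosses $c_m$ once. By (c) we have $q(d_m+c_m)=q(d_m)+1$, so we may assume $q(d_m)=0$. There remain one handle in $F_0$ and three in $F_1$. By (c) each contains a non-separating simple closed curve $x_l$ with $q(x_l)=1$, and in the handle containing $c_0$ we take $x_l=c_0$. Choose $y_l$ in the same handle crossing $x_l$ once, for $1\le l\le4$.

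\emph{The embeddings.} Fix six cyclically ordered angles $\theta_1,\dots,\theta_6$. Push the three annuli $\{\theta_{2m-1}\le\theta\le\theta_{2m}\}\subset\pa V_1$ slightly into $X$, keeping their boundaries fixed. Together with the vertical and small tori, they divide $X$ into a main region and seven solid tori, one behind each annulus and one inside each small torus.

Form connected sums along disjoint arcs in the main region, as follows. The first surface is the sum of one vertical torus, one annulus and two small tori. The second is the sum of the other three vertical tori, two annuli and two small tori. We join each annulus and each small torus directly to a vertical torus. The inside of the connecting tube then leads from the corresponding solid torus to the far side of the vertical torus, which lies in the main region. Hence the complement of the two surfaces in $X$ is connected.

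These surfaces are orientable and have the topological types of $F_0$ and $F_1$. For either orientation, $t$ gives the boundary orientation on exactly one end of each annulus. By Proposition~\ref{prop:periodic} and the classification of surfaces, we can identify them with $F_0$ and $F_1$ so that the coordinates $t$ agree and, up to orientation,
\begin{itemize}\itemsep=0pt
\item $c_m$ and $d_m$ are the meridian and the standard longitude of a small torus;
\item $x_l$ is a fiber and $y_l$ is a curve $\gamma_l\times\{\mathrm{pt}\}$ in the $l$-th vertical torus.
\end{itemize}
This gives 4). Thicken to orientation-preserving embeddings of $F_i\times[-\eps,\eps]$, given on the boundary by $(t,s)\mapsto(\theta_m\pm s,t)$. The sign is the one in Proposition~\ref{prop:periodic}, since both are determined in the same way by the orientations.

\emph{The map on $H$.} Let $H$ be the union of $V_1$ and the two thickened surfaces. Choose an orientation-preserving covering $u$ of the circle with $u(\theta_m+s)=4\pi s$ modulo $2\pi$ for $|s|\le\eps$. The number $n_m\ge1$ of turns that $u$ makes between $\theta_m$ and $\theta_{m+1}$ is at our disposal. The formulas in 1) and 2) define a map $f_0$ on $H$. It is branched with edge $U_1$. It is locally injective along $\pa H$, so it extends as an immersion over a collar.

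\emph{The spin structure.} Let $\lambda$ be a circle $\{\theta=\mathrm{const}\}$ in $\pa V_1$. The classes of the fiber, of $\lambda$ and of $y_1,\dots,y_4$ are linearly independent in $H_1(X;\Z/2)$. By (a), there is a spin structure $\fs$ on $X$ such that $q_\fs=1$ on the fiber and $q_\fs=q$ on $y_1,\dots,y_4$ and on one circle of $\pa F_0$. Extend it to $W\setminus(U_1\cup U_2)$. By (b) it does not extend over $U_2$.

Let $\omega\in H^1(H\setminus U_1;\Z/2)$ be the difference of $\fs$ and $\fs_{f_0}$. It vanishes on $x_l$ and $y_l$ by construction, and on $c_m$ and $d_m$ for $m\ge1$ by (b). It vanishes on all six boundary circles, since they are homologous to $\lambda$. Hence $\omega$ restricts to zero on $F_0$ and on $F_1$.

Now $H\setminus U_1$ retracts to $F_0\sqcup F_1$ with the six annuli $\{\theta_m\le\theta\le\theta_{m+1}\}$ attached. By the Mayer--Vietoris sequence, $\omega$ is a sum of some of the classes $\omega_m$ that count crossings of the $m$-th annulus. Increasing $n_m$ by one rotates the pulled-back frame by one more full turn across that annulus, and so changes $\fs_{f_0}$ by $\omega_m$. We can therefore choose the $n_m$ so that $\omega=0$.

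Theorem~\ref{thm:relative}, with $R_0=U_1$ and $L=U_2$, now extends $f_0$ to $W$. Lemma~\ref{lem:normal}, applied to $V_2$, gives 3) without changing the map on $H$.
\end{proof}

\section{Proof of Main Theorem: reflection of the truncations}\label{sec:main}

A \emph{necklace of length $n$} is a cyclic sequence of $n$ closed round balls in $\R^3$, such that consecutive boundary spheres meet orthogonally and non-consecutive balls are disjoint. The boundary of its union consists of $n$ spherical annuli, which we call \emph{sides}. They meet along $n$ round circles, which we call \emph{corners}.

\begin{Lemma}\label{lem:necklace}
Let $K\subset\R^3$ be a smooth knot. For every sufficiently large $n$ there is a necklace of length $n$ whose union is a tubular neighborhood of $K$ and whose corners are meridians. These neighborhoods shrink to $K$ as $n\to\infty$.
\end{Lemma}

\begin{proof}
Starting from a point of $K$, advance along $K$ by $n$ chords of a small length $\ell$. The total arclength covered is continuous in $\ell$ and equals $n\ell(1+O(\ell^2))$. So for large $n$ there is a value $\ell=O(1/n)$ for which the polygon closes after one circuit. Take the balls of radius $\ell/\sqrt2$ about its vertices. Consecutive spheres are orthogonal. Non-consecutive vertices are at distance at least $(2-o(1))\ell>\sqrt2\,\ell$, so their balls are disjoint.

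At scale $\ell$ the configuration converges, uniformly along $K$, to a straight chain of balls. The sides of that chain are transverse to the rays normal to its axis. Hence, for large $n$, the boundary of the union is a radial graph over the normal circle bundle of $K$, and the corners are meridians.
\end{proof}

\begin{proof}[Proof of Main Theorem]
Let $j_1,j_2$ be as in Theorem~\ref{thm:fillings}. Their cores form a link, which we may take to be smooth and contained in $\R^3$. For all sufficiently large even integers $N_1,N_2$, Lemma~\ref{lem:necklace} gives disjoint necklaces of these lengths about the two cores. By uniqueness of tubular neighborhoods, an orientation-preserving homeomorphism of $S^3$ carries each $j_i(D^2\times S^1)$ onto the corresponding necklace, and carries $N_i$ of the circles $\{|z|=1,\ t=\mathrm{const}\}$ onto its corners. Compose $j_1$, $j_2$ and all the maps $f_{a,b}$ with this homeomorphism.

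The corners divide $\pa P$ into $N=N_1+N_2$ arcs. Over an arc $I$, the map $f_{a,b}$ takes the boundary of $X_{a,b}$ into one round sphere. Let $r_I$ be the inversion in that sphere. Colour the arcs of each circle alternately by $(1,0)$ and $(0,1)\in(\Z/2)^2$.

Reversing orientation changes the sign of the Euler number, so we may assume $e\ge0$. Take four \emph{chambers}, indexed by $(\Z/2)^2$:
\[
 X^{(0,0)}=X_{e,0},\qquad X^{(1,0)}=X^{(0,1)}=X^{(1,1)}=X_{0,2e}.
\]
Write $f^v$ for the immersion of $X^v$. By \eqref{eq:bv}, all four immersions have the same boundary values, of degree $k+8e$ on the first torus. For each arc $I$ of colour $w$ and each $v$, glue $X^v$ to $X^{v+w}$ over $I$ by the identity in the coordinates $(\theta,t)$. Four chambers meet along each corner, and the result is a closed connected three-manifold $Y$.

We define an atlas on $Y$ as follows.
\begin{itemize}\itemsep=0pt
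\item In the interior of $X^v$, use $f^v$.
\item Near a point over the interior of an arc $I$ of colour $w$, use $f^v$ on $X^v$ and $r_If^{v+w}$ on $X^{v+w}$. These agree on the common boundary, and they map half-neighborhoods to opposite sides of the sphere.
\item Near a point over the common endpoint of arcs $I,I'$ of colours $w,w'$, use
\[
 f^v,\qquad r_If^{v+w},\qquad r_{I'}f^{v+w'},\qquad r_Ir_{I'}f^{v+w+w'}
\]
on the four chambers. The two spheres are orthogonal, so $r_I$ and $r_{I'}$ commute. Hence these maps agree on common boundaries and fill the four quadrants about the corner.
\end{itemize}
Each of these maps is a local homeomorphism. The transition maps lie in the group $\Gamma$ generated by the $r_I$, so $Y$ has a flat conformal structure.

The gluing preserves the oriented fibers. Thus $Y$ is an oriented circle bundle over a closed surface $\Sigma$ made of four copies of $P$. Giving the copies indexed by $(1,0)$ and $(0,1)$ the opposite orientation makes $\Sigma$ oriented. The boundaries of the copies form a graph with $N$ vertices and $2N$ edges, so
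\[
 \chi(\Sigma)=4\chi(P)-N=-32-N,\qquad g=17+\tfrac12(N_1+N_2).
\]
The integers $N_1,N_2$ are arbitrary even numbers above a bound that does not depend on $e$. Hence every genus above some absolute constant $g_0$ occurs.

The constant sections agree over the graph. So the Euler number of $Y$ is the signed sum of the four relative Euler numbers, which is $\pm e$. Therefore $Y$ is homeomorphic to $Y_{g,e}$, and hence diffeomorphic to it.

A loop that crosses the sides over $I_1,\dots,I_m$ in this order has holonomy $r_{I_1}\cdots r_{I_m}$. This depends only on its projection to $\Sigma$, and not on $e$. The spheres are pairwise disjoint or orthogonal and bound a right-angled polyhedron in hyperbolic four-space, so $\Gamma$ is discrete by Poincar\'e's polyhedron theorem.
\end{proof}

Each chamber has trivial holonomy, so it lifts to the holonomy cover, and $f^v$ is not injective. Hence the structure is not the quotient of a domain in $S^3$ by a group of M\"obius transformations.

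\subsection{Plane bundles with hyperbolic ends}

\begin{proof}[Proof of Corollary \ref{cor:ends}]
Let $h$ be a locally conformally flat metric on $Y_{g,e}$, and let $A$ be its Schouten tensor, viewed as an endomorphism. For small $x>0$ the metric
\begin{equation}\label{eq:end}
 x^{-2}\Big(dx^2+h\big((1-\tfrac12x^2A)\,\cdot\,,(1-\tfrac12x^2A)\,\cdot\,\big)\Big)
\end{equation}
has constant curvature $-1$; see \cite[Chapter~7]{FG}. Place it on a collar of the boundary of the disc bundle, and extend it over the remaining compact set by a partition of unity.
\end{proof}

\section{The eta invariant}\label{sec:eta}

We finish by proving Theorem~\ref{thm:eta}, which states that $\eta(Y)=-1-e$ for $e>0$. Let $Y'$ be the manifold obtained as in Section~\ref{sec:main} from four copies of $X_{0,2e}$. It is a trivial circle bundle, and translating the indices by $(1,0)$ is an orientation-reversing conformal map. Hence $\eta(Y')=0$. We apply the signature theorem to a cobordism from $Y'$ to $Y$.

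\begin{proof}[Proof of Theorem \ref{thm:eta}]
\emph{Relative Pontryagin numbers.} Let $Z$ be a compact oriented four-manifold with a flat conformal structure on its boundary. Suppose that the flat $\R^{4,1}$-bundle $\mathcal V$ defined by the holonomy extends as a flat bundle over $Z$. Give the interior of $Z$ a metric $G$ equal to \eqref{eq:end} near the boundary. The Pontryagin form is conformally invariant, and $x^2G$ has totally geodesic boundary. So \cite{APS} gives
\begin{equation}\label{eq:APS}
 \sgn(Z)=\tfrac13p(Z)-\eta(\pa Z),\qquad p(Z)=\int_Zp_1(G).
\end{equation}

The connection $\nabla_v(w,\varphi)=(\nabla_vw+\varphi v,\ d\varphi(v)+G(v,w))$ on $TZ\oplus\R$ has the same Pontryagin form as $G$, by the first Bianchi identity. Near the boundary it is flat and identifies $TZ\oplus\R$ with $\mathcal V$. Thus $p(Z)$ is the relative Pontryagin number of $(TZ\oplus\R)-\mathcal V$. Over a chamber $\mathcal V$ is trivial, and the identification is, up to homotopy, the pull-back of the stable framing of $S^3=\pa D^4$.

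\emph{One period.} Inserting one period in $F_i\times[-\eps,\eps]$ is $(-1)$-surgery on the twisting curves, counted with multiplicity. There are four of them for $i=0$ and five for $i=1$. Let $C_i$ be the trace of this surgery. The map $\Phi_i$ stably frames $\pa C_i$, except over the annuli $\pa F_i\times[-\eps,\eps]$. There the framings before and after the insertion differ by two full turns about the $t$-direction. Interpolate between them by a null-homotopy of the double turn that is independent of $t$, using for $F_1$ the pull-back of the choice for $F_0$. This defines relative Pontryagin numbers $p(C_i)$. We claim that
\begin{equation}\label{eq:six}
 p(C_1)=2p(C_0)+6 .
\end{equation}

The part of $C_0$ containing the two handles along $c_1$ is a neighborhood of a sphere of self-intersection $-2$. It is the resolution of the singularity $\{xy=w^2\}$, fibered in annuli by $w$. The double cover $(\xi,\zeta)\mapsto(\xi^2,\zeta^2,\xi\zeta)$ of this singularity is the model $w=\xi\zeta$ for the single handle along $c_0$. Hence $C_1\#\overline{\CP}{}^2$ is a double cover of $C_0$, ramified along the exceptional sphere $R$ and compatible with the boundary framings.

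A smooth metric on $C_0$ pulls back to a metric with cone angle $2\pi\beta=4\pi$ along $R$. By the signature formula for such metrics, \cite{AL} and \cite[Section~6.1]{AG}, the edge adds the local term $(1-\beta^2)[R]^2=3$ to the Pontryagin number. Blowing down $R$ adds another $3$. This proves \eqref{eq:six}.

\emph{The cobordism.} In the chamber $X^{(0,0)}$ of $Y'$, remove the $2e$ periods of $F_0$ and then insert $e$ periods of $F_1$. Let $Z$ be the trace of these surgeries, a cobordism from $Y'$ to $Y$. The bundle $\mathcal V$ extends flatly over $Z$ because it is trivial on the chamber.

On the first boundary torus of the chamber, the chosen interpolations form a loop of framings. It differs from the constant loop by a map to the orthogonal group that does not depend on $t$. Such a map factors through a surface, so it does not affect the Pontryagin number. By additivity and \eqref{eq:six},
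\[
 p(Z)=e\,p(C_1)-2e\,p(C_0)=6e .
\]

To compute the signature, attach $\Sigma\times D^2$ to $Z$ along $Y'$. The removed periods give $8e$ handles along split unknots, with reversed orientation. The inserted periods give $4e$ handles along split unknots and $e$ handles along fibers, all with framing $-1$. Blowing down the last $e$ handles raises the self-intersection of $\Sigma$ from $0$ to $e$. The result is therefore
\[
 E\;\#\;8e\,\CP^2\;\#\;5e\,\overline{\CP}{}^2,
\]
where $E$ is the disc bundle with Euler number $e$. In particular $Y$ has the orientation specified in the theorem. By Novikov additivity $\sgn(Z)=1+3e$, and \eqref{eq:APS} gives
\[
 \eta(Y)=\eta(Y')+2e-(1+3e)=-1-e.\qedhere
\]
\end{proof}

\end{document}
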